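\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title{Random manifolds at large codimension\\ and the uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a three dimensional elastic manifold with $N$ transverse components in a Gaussian random potential, at any temperature. For every $\alpha<1/3$ and every large enough finite $N$, we prove that the wandering exponent for short range disorder is at most $N^{-\alpha}$. The previous bound was $1/4$. For potentials whose correlations decay as $|\om|^{2(1-\gamma)}$, we prove that the replica value $\zeta=1/(2(1+\gamma))$ is exact throughout $1<\gamma\le N^\alpha/2-1$. The proof rests on an uncertainty principle for local functions of the disorder.
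\end{abstract}

\section{Introduction}

The mean field theory of a pinned manifold involves two limits. The number $N$ of transverse components is sent to infinity, which makes the problem soluble. The length scale is sent to infinity, which defines the exponents. A real manifold has a finite $N$, so one would like to know what survives when the second limit is taken first. Perturbation theory is of little help here, because it does not see the metastable states.

The prediction to be tested comes from the Gaussian variational method with broken replica symmetry \cite{MP,Mezard}. For a manifold of dimension $D$, in a potential whose correlations behave as $|\om|^{2(1-\gamma)}$ at large transverse distance, it gives the wandering exponent
\begin{equation}\label{flory}
\zeta=\frac{4-D}{2(1+\gamma)},
\end{equation}
in agreement with the Imry--Ma, or Flory, argument \cite{IM}. The method is expected to be exact at $N=\infty$. For $D=3$ it then predicts (\ref{flory}) for all $\gamma$, and $\zeta=0$ for short range disorder. The expansion around $D=4$ suggests that at large finite $N$ the short range exponent is close to $(4-D)/(4+N)$ \cite{BF}.

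Part of this picture has been proved. Ben Arous and Kivimae computed the free energy at $N=\infty$, and for $D=1$ they obtained the exponents with the limit $N\to\infty$ taken first \cite{BK}. At finite $N$, Dembin, Elboim and Peled proved (\ref{flory}) for ground states in a fractional Brownian potential, which is the range $0<\gamma<1$ \cite{DEP} (see also \cite{OPW}). Much less is known for decaying correlations, $\gamma>1$. Lacoin showed that (\ref{flory}) is a lower bound for long range directed polymers \cite{Lacoin}. For ground states in a finite range potential, Dembin, Elboim, Hadas and Peled proved $(4-D)/(4+N)\le\zeta\le(4-D)/4$ \cite{DEHP}. For lines, the corresponding upper bound was recently improved by a small power in isotropic first passage percolation \cite{BSS,AB}. For $D=3$ we know of no published improvement on $1/4$, for any $N$.

In this paper we show that for $D=3$ the short range exponent is at most $N^{-1/3+o(1)}$. Together with the lower bound $1/(4+N)$, this places the correction to the $N=\infty$ value between two powers of $1/N$. We also show that (\ref{flory}) has no finite $N$ correction at all, for $\gamma$ as large as $N^{1/3-o(1)}$.

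The new ingredient is the following observation. Suppose that a function of the disorder depends only on a ball of radius $W$ in transverse space. Its fluctuations are then at most of order $W/N$ times its gradient under translations of the disorder. For the free energy, this gradient is the elastic force. Several other ingredients are borrowed. The tilt symmetry is classical \cite{SVBO}, and the way we turn it into height bounds, scale by scale, is that of \cite{DEHP}. Improving the constant in a fluctuation bound assumed at all scales is also the strategy of \cite{BSS,AB}, although their gain has a different origin.

\section{The manifold and its exponents}

Let $\Lambda=\{1,\dots,L\}^3$. A configuration is a field $\om_x\in\R^N$ which vanishes outside $\Lambda$. Its energy is
\begin{equation}\label{ham}
H[\om]=\frac12\sum_{x\sim x'}|\om_x-\om_{x'}|^2+\sum_{x\in\Lambda}V_x(\om_x),\qquad V_x=k*\xi_x .
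\end{equation}
The $\xi_x$ are independent white noises on $\R^N$. The kernel $k\neq0$ and its gradient are square integrable, so $V_x$ is a continuous stationary Gaussian field. We assume that, for some $\gamma\ge1$,
\begin{equation}\label{tail}
\epsilon(R)^2\equiv\int_{|y|>R}k(y)^2\,dy\le C_0R^{2(1-\gamma)}\qquad(R\ge1).
\end{equation}
Short range kernels, such as Gaussian or compactly supported ones, satisfy this for every $\gamma$. The power law case is
\begin{equation}\label{power}
k(y)\asymp(1+|y|)^{1-\gamma-N/2},\qquad 1<\gamma<1+N/2,
\end{equation}
where $\asymp$ means that the ratio stays between two positive constants. The covariance of $V_x$ is then of order $|y|^{2(1-\gamma)}$ at large distance.

We write $F=-T\ln\int d\om\, e^{-H/T}$ for the free energy and $\langle\cdot\rangle$ for the thermal average. The symbols $\PP$, $\E$ and $\|\cdot\|_p$ refer to the joint law of the disorder and of one thermal sample. The temperature lies in $(0,T_0]$, with $T_0$ arbitrary.

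\begin{theorem}\label{upper}
For each $0<\alpha<1/3$ there is $N_0(\alpha)$ with the following property. Let $N\ge N_0$, assume (\ref{tail}), and put
\[
\zeta=\max\Big\{N^{-\alpha},\ \frac1{2(1+\gamma)}\Big\}.
\]
Then for every $p<\infty$ there is a constant $C$, independent of $L$ and $T$, such that
\[
\big\|\max_x|\om_x|\big\|_p\le CL^{\zeta},\qquad \|F-\E F\|_p\le CL^{1+2\zeta}.
\]
\end{theorem}

\begin{theorem}\label{exact}
If moreover (\ref{power}) holds with $1<\gamma\le N^\alpha/2-1$, so that $\zeta=1/(2(1+\gamma))$, then uniformly in $L$ and $T$
\[
L^{-3}\sum_{x\in\Lambda}\E|\om_x|^2\asymp L^{2\zeta},\qquad \operatorname{Var}F\asymp L^{2+4\zeta}.
\]
\end{theorem}

Both theorems also hold at $T=0$. The ground state is almost surely unique \cite[Lemma 2.6]{KP}, so the Gibbs measure converges to it as $T\to0$, and the uniform moment bounds let us pass to the limit.

Until the end of Section \ref{multi}, constants $C$ and $c$ depend only on $\alpha$, and $N$ is large in terms of $\alpha$.

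\section{Boundary conditions and forces}

We shall look at pieces of the manifold, on which the rest acts as a fluctuating boundary condition. A box $Q\subset\mathbb Z^3$ has \emph{size} $r$ if each side has at most $r$ sites, and $\partial Q$ is its outer boundary. A \emph{system} on $Q$ is defined by the energy (\ref{ham}) of the sites of $Q$ and of the edges touching $Q$, the values on $\partial Q$ being integrated against an arbitrary finite measure. It is \emph{$\rho$-bounded} if this measure is carried by $\max_{\partial Q}|\om|\le\rho$. All our systems are $\rho$-bounded for some $\rho$. For $S\subset Q$, we denote by $\Delta_S$ the change of the free energy when the noises $(\xi_x)_{x\in S}$ are replaced by independent copies.

Let $F_\cA$ and $\E_\cA$ refer to the system restricted to a set $\cA$ of configurations. We use three facts about restriction.
\begin{itemize}
\item[(R1)] For $X\ge0$ one has $\E[X1_\cA]\le\E_\cA X$. Also $0\le F_\cA-F\le T$, except with probability $2\PP(\om\notin\cA)$. Indeed $F_\cA-F=-T\ln\langle1_\cA\rangle$.
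\item[(R2)] Suppose that $\cA$ involves only sites outside a box $Q'\subset Q$. Suppose that it forces $|\om-\bar h|\le\rho$ on $\partial Q'$, where $\bar h$ is deterministic and harmonic in $Q'$. Given the noise outside $Q'$, the field $\om-\bar h$ is then a $\rho$-bounded system on $Q'$ with free energy $F_\cA$. Indeed, subtracting $\bar h$ translates the noise and changes the elastic energy by a boundary term.
\item[(R3)] If $\cA$ is a finite disjoint union of sets $\cA_i$, a change of the noise changes $F_\cA$ by at most the largest change of the $F_{\cA_i}$.
\end{itemize}
We also use three standard inequalities, for $p\ge2$ and a partition of $S$ into $S_1,\dots,S_m$:
\begin{align}
\|\Delta_S\|_p&\le C\|k\|_{L^2}\sqrt{p|S|},\label{gauss}\\
\|\Delta_S\|_p^2&\le4p\sum_i\|\Delta_{S_i}\|_p^2,\label{rio}\\
\|\Delta_S\|_p&\le C\sqrt{pm}\;\sigma+Cp\,m^{1/p}\max_i\|\Delta_{S_i}\|_p .\label{ros}
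\end{align}
In the last one, $\sigma^2$ is a uniform bound on the variance of the free energy given the noise outside $S_i$. The first is Gaussian concentration. The other two are the inequality of Rio \cite{Rio} and the Rosenthal--Burkholder inequality \cite[Theorem 4.1]{Pinelis}, applied to the martingale which reveals the $S_i$ in turn. They hold for restricted free energies as well.

Now let $\phi$ be a real function supported in $S\subset Q$. Its stiffness and its force are the sums over edges
\[
\kappa=\sum|\nabla\phi|^2,\qquad f_\phi=\sum\nabla\phi\,\nabla\om\ \in\R^N .
\]
For $u\in\R^N$, let $\theta_u$ translate each $\xi_x$ by $\phi_xu$. This preserves the law of the noise. The change of variables $\om\to\om+\phi u$ gives
\begin{equation}\label{tilt}
e^{-(F\circ\theta_u-F)/T}=\big\langle e^{-(u\cdot f_\phi+\kappa|u|^2/2)/T}\big\rangle .
\end{equation}
Writing $\partial\Psi$ for the gradient of $\Psi\circ\theta_u$ at $u=0$, we get $\partial F=\langle f_\phi\rangle$.

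Take $u=-t\hat e/\kappa$, with $\hat e$ a unit vector and $t>0$. By (\ref{tilt}), the thermal probability of $\hat e\cdot f_\phi\ge t$ is at most $\exp[(F-F\circ\theta_u-t^2/2\kappa)/T]$. Comparing $F$ and $F\circ\theta_u$ with the same resampled free energy shows that $F-F\circ\theta_u$ is a difference of two variables distributed as $\Delta_S$. Hence
\[
\PP(\hat e\cdot f_\phi\ge t)\le2\PP(|\Delta_S|\ge t^2/8\kappa)+e^{-t^2/4\kappa T}.
\]
There is a set of $5^N$ unit vectors for which $|f|\le2\max\hat e\cdot f$ for all $f$. Therefore
\begin{equation}\label{force}
\|f_\phi\|_{2p}^2\le C\kappa\,(\|\Delta_S\|_p+pT)\qquad(p\ge N).
\end{equation}

The displacement is a sum of such forces, one per scale. Let $Q$ have size $r$, and let $h$ be the harmonic extension of $\om$ from $\partial Q$. For a cube $I$, let $3I$ and $5I$ be its concentric dilates. For $x\in Q$ and $j\ge0$, let $I$ be the dyadic cube of side $2^j$ containing $x$. Define $h_j(x)$ as the value at $x$ of the harmonic extension of $\om$ from the boundary of $Q\cap5I$. This box has size $r_j=\min(5\cdot2^j,r)$. Put $h_{-1}=\om$, and stop at the first $j$ with $2^j\ge r$, where $h_j=h$.

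\begin{lemma}\label{modes}
For any event $E$ and $p\ge1$,
\[
\big\|1_E\max_Q|h_{j-1}-h_j|\big\|_{2p}\le C(r/r_j)^{3/2p}\sup_\phi\|1_Ef_\phi\|_{2p}.
\]
The supremum is over the $\phi$ with $\kappa\le C/r_j$ which are supported in a sub-box of size $r_j$.
\end{lemma}

\begin{proof}
Let $G_U$ be the Dirichlet Green function of a box $U$. The force of $G_U(x,\cdot)$ is $\om_x$ minus the harmonic extension from $\partial U$, and its stiffness is $G_U(x,x)\le C$. A union bound over $x$ settles the case $j=0$.

For $j\ge1$, take a dyadic cube $I$ of side $2^{j-1}$ with parent $I'$. Put $U=Q\cap5I$ and $U'=Q\cap5I'$. Let $a$ be the difference of the harmonic extensions from $\partial U$ and $\partial U'$, set to zero outside $Q$. For $x\in Q\cap3I$, $a(x)$ is the force of $G_{U'}(x,\cdot)-G_U(x,\cdot)$. Its stiffness is $G_{U'}(x,x)-G_U(x,x)$, which is the mean of $G_{U'}(\cdot,x)$ at the point where a random walk from $x$ leaves $U$. That point is outside $Q$ or at distance at least $2^{j-1}$ from $x$, so $\kappa\le C2^{-j}$.

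The function $|a|$ is subharmonic in $5I$. Its maximum on $I$ is thus at most $C$ times its average on $3I$. Finally, at most $C(r/r_j)^3$ cubes $I$ meet $Q$. (For the estimates on lattice harmonic functions used here and below, see \cite{LL}.)
\end{proof}

The harmonic part carries little entropy away from the boundary.

\begin{lemma}\label{net}
Let $Q'\subset Q$ be concentric cubes. Let $Q$ have size $r$, and let $Q'\cup\partial Q'$ be at distance at least $cr$ from the complement of $Q$. For each integer $l\ge1$ there is a list of at most $\exp(CNl^4)$ functions harmonic in $Q$ such that every harmonic $h$ with $|h|\le1$ is within $2^{-l}$ of one of them on $Q'\cup\partial Q'$.
\end{lemma}

\begin{proof}
If $r\le Cl$ there are at most $Cl^3$ sites, and a volume bound suffices. Otherwise insert $l$ nested cubes between $Q$ and $Q'\cup\partial Q'$, with gaps of order $r/l$. Consider the functions harmonic in $Q$ and bounded by $1$ on one of these cubes. By the gradient estimate, the next cube splits into $Cl^3$ cells on which they oscillate by at most $1/8$. Sort them by their values at one site per cell, with accuracy $1/8$. This gives $\exp(CNl^3)$ classes, each of diameter at most $1/2$ on the smaller cube. Subtract a representative of the class, multiply by $2$, and repeat $l$ times.
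\end{proof}

\section{Local functions of the noise}\label{local}

We now come to the estimate which improves with $N$. Its proof is the Fourier argument behind Nash's inequality \cite{Nash}, applied to the translations of the noise. In this section $\|\cdot\|$ is the $L^2$ norm.

\begin{lemma}[Uncertainty principle]\label{unc}
Let $\phi=1$ on a set $B$, and let $\E_B$ average over $(\xi_x)_{x\in B}$. Let $\Psi$ be a function of the noise in the $L^2$ domain of $\partial$. Let $\Psi'$ be its value after resampling the noise on $B\times\{|y|>d\}$. Then
\[
\|\Psi-\E_B\Psi\|\le\frac{16e\,d}{N}\,\|\partial\Psi\|+2\|\Psi-\Psi'\|.
\]
\end{lemma}

\begin{proof}
Put $G=\Psi-\E_B\Psi$, and let $G^\circ$ be its average over the noise on $B\times\{|y|>d\}$. Then $\|G^\circ\|\le\|G\|$ and $\|G-G^\circ\|\le\|\Psi-\Psi'\|$. The $\theta_u$ form a unitary group which commutes with $\E_B$, so $\|\partial G\|\le\|\partial\Psi\|$.

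Let $|u|>2d$ and fix the noise outside $B$. Then $G^\circ$ and $G^\circ\circ\theta_u$ are centred and depend on disjoint parts of the noise. Thus $\E[G^\circ\,(G^\circ\circ\theta_u)]$ vanishes for $|u|>2d$. This correlation function is the Fourier transform of the spectral measure of $G^\circ$. The spectral measure therefore has a density bounded by $(2\pi)^{-N}v_N(2d)^N\|G^\circ\|^2$, where $v_N\le(2\pi e/N)^{N/2}$ is the volume of the unit ball.

Let $\Pi$ be the spectral projection on momenta smaller than $z=N/(8ed)$. We obtain
\[
\|\Pi G^\circ\|^2\le(2edz/N)^N\|G^\circ\|^2\le\|G\|^2/4 .
\]
Since $\|G-\Pi G\|\le\|\partial G\|/z$, it follows that $\|G\|\le\frac12\|G\|+\|G-G^\circ\|+\|\partial\Psi\|/z$.
\end{proof}

Because of (\ref{force}), we need deviations of probability $e^{-N}$, and the variance alone is not enough. We get them by applying Lemma \ref{unc} to $e^{nF}$, block after block. This adapts the usual passage from a Poincar\'e inequality to concentration \cite{AS,BL}.

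\begin{lemma}\label{conc}
Consider a system on $Q$ and a partition $B_0,\dots,B_m$ of $Q'\subset Q$. For $i\ge1$, let $\phi_i$ be supported in $Q'$ and equal to $1$ on $B_i$. Let $X_i$ be the change of $F$ when the noise on $B_i\times\{|y|>d\}$ is resampled, and let $X_0=\Delta_{B_0}$. Suppose that $q\ge N$ and
\[
\PP(|X_i|>\sigma_i)\le5e^{-q}\quad(i\ge0),\qquad\|f_{\phi_i}\|_q\le N\sigma_i/d\quad(i\ge1).
\]
Put $\Sigma=\sum\sigma_i^2$ and $a=C_1(q\max\sigma_i+\sqrt{q\Sigma})$, with $C_1$ a large numerical constant. If $m\le e^{q/4}$ and $a\le e^{q/20}\min\sigma_i$, then
\[
\PP(|\Delta_{Q'}|>2a)\le e^{-q/100}.
\]
\end{lemma}

\begin{proof}
Freeze the noise outside $Q'$, which the translations do not touch. Put $Y_i=d|\langle f_{\phi_i}\rangle|/(N\sigma_i)$. By Markov's inequality, apart from frozen noises of total probability $6(m+1)e^{-q/2}$, we have conditionally
\[
\PP(|X_i|>\sigma_i)\le e^{-q/2},\qquad \E Y_i^q\le e^{q/2}
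\]
for all $i$. The second bound gives $\E[Y_i^2;Y_i>e]\le e^{2-q/2}$. We work with such a frozen noise.

Let $\hat F$ be $F$ minus its median, truncated to $[-a,a]$. For $|n|\le q/(20a)$ put $\Psi=e^{n\hat F}$, so that $e^{-q/20}\le\Psi\le e^{q/20}$. Let $\Psi_i$ be its mean given the noise in $B_0,\dots,B_i$, and let $\Psi_{-1}=\E\Psi$.

The resampling which defines $X_i$ changes $\Psi$ by at most
\[
2|n|\sigma_i\Psi+2|n|ae^{q/20}1_{|X_i|>\sigma_i}.
\]
For the translations along $\phi_i$ we have
\[
(d/N)|\partial\Psi|\le e|n|\sigma_i\Psi+|n|\sigma_ie^{q/20}Y_i1_{Y_i>e}.
\]
In both formulas the last term has norm at most $C|n|\sigma_ie^{-q/20}\le C|n|\sigma_i\|\Psi_i\|$. The conditional mean commutes with the translations. For $i\ge1$, Lemma \ref{unc} applied to $\Psi_i$ therefore gives
\[
\|\Psi_i-\Psi_{i-1}\|\le C|n|\sigma_i\|\Psi_i\|.
\]
For $i=0$ the same bound follows from the resampling estimate alone.

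Now $\|\Psi_i\|^2=\|\Psi_{i-1}\|^2+\|\Psi_i-\Psi_{i-1}\|^2$, and $C|n|\sigma_i\le1/2$ if $C_1$ is large. Taking the product over $i$,
\[
\E e^{2n\hat F}\le e^{Cn^2\Sigma}\,(\E e^{n\hat F})^2 .
\]
Iterating with $n/2,n/4,\dots$ gives $\ln\E e^{n\hat F}\le n\E\hat F+Cn^2\Sigma$. In particular $\operatorname{Var}\hat F\le C\Sigma$. Since $0$ is a median, $|\E\hat F|\le C\sqrt\Sigma\le a/2$. The choice $n=\pm q/(20a)$ yields $\PP(|\hat F|\ge a)\le2e^{-q/80}$. Apply this before and after resampling $Q'$, and add the probability of the discarded frozen noises.
\end{proof}

\section{Random potential: multiscale approach}\label{multi}

Let us first give the idea, in the manner of Imry and Ma. Suppose that the manifold stays within a distance $W$, and that each dyadic scale displaces it by $v$. A block of side $\ell$ feels a force $\ell v$, so by Lemma \ref{unc} its free energy fluctuates by at most $\ell vW/N$. A cube of side $r$ can move in $N$ directions, and can thus exploit fluctuations of probability $e^{-N}$. Cut it into $N$ blocks of side $rN^{-1/3}$. Such a fluctuation is at most the sum of the typical fluctuations of the blocks, that is $rN^{-1/3}vW$. Balancing this against the elastic cost $rv^2$ gives $v\lesssim N^{-1/3}W$. So $W$ grows by a factor $1+O(N^{-1/3})$ per scale. The rest of this section turns this heuristic into a proof.

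Put $\eta=(1/3-\alpha)/15$ and $\lambda_0=N^\eta$. For $\lambda\ge\lambda_0$ and an amplitude $A$, define
\[
p=p(\lambda)=N\lambda^5,\qquad g=g(\lambda)=\lambda^{5+1/\eta},\qquad w(r)=Ar^\zeta,\qquad s(r)=r\,w(r)^2 .
\]
Then $6/\zeta\le N\le p\le g$, and any fixed power of $g$ is smaller than $e^{\sqrt\lambda}$. Moreover
\begin{equation}\label{slow}
g(\lambda+1+\zeta\ln x)^8\le Cg(\lambda)^8x^{\zeta/2}\qquad(x\ge1).
\end{equation}
We shall convert tails into moments as follows. Let $\nu\le8$, and suppose that $\PP(|X|>bg(\mu)^\nu)\le Ce^{-p(\mu)}$ for all $\mu\ge\lambda$. Summing over $\mu=2^i\lambda$ then gives $\|X\|_{p(\lambda)}\le Cbg(\lambda)^\nu$.

Fix $L$. For $1\le r\le L$ and $\lambda\ge\lambda_0$, a system has \emph{type} $(r,\lambda)$ if its box has size $r$ and it is $w(r)e^\lambda$-bounded. It then has type $(r,\mu)$ for all $\mu\ge\lambda$. The statement to be improved is
\begin{quote}
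$\mathrm H(A)$: for all $r$ and $\lambda$, every system of type $(r,\lambda)$ satisfies $\|\Delta_Q\|_p\le s(r)g^8$.
\end{quote}
By (\ref{gauss}), it holds when $A$ is large in terms of $L$. We shall prove that
\begin{equation}\label{halve}
\mathrm H(A)\ \Longrightarrow\ \mathrm H(A/2)\qquad\text{for } A\ge A_0 ,
\end{equation}
where $A_0$ depends on $\alpha,N,k,C_0,T_0$, but not on $L$. From now on we assume $\mathrm H(A)$, and we increase $A_0$ whenever needed. We write $w=w(r)$, $s=s(r)$ and $\Omega=\max_{Q\cup\partial Q}|\om|$.

\subsection{Rough bounds}

\begin{lemma}\label{tube}
A system of type $(r,\lambda)$ satisfies, for every $j\ge0$,
\[
\big\|\max_Q|\om-h_j|\big\|_{2p}\le w\big[g^5(r_j/r)^{\zeta/2}+e^{-\lambda}\big].
\]
In particular, except with probability $e^{-2p}$, one has $\max_Q|\om-h|\le wg^6$ and $\Omega\le2we^\lambda$.
\end{lemma}

\begin{proof}
Let $\mu\ge\lambda$, and let $Q'$ be a sub-box of size $r_i$. Restrict to $|\om|\le we^\mu$ on $\partial Q'$. By (R2) this gives a system of type $(r_i,\mu+\zeta\ln(r/r_i))$. By $\mathrm H(A)$, (\ref{force}), (\ref{slow}) and (R1), the forces of Lemma \ref{modes} satisfy
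\[
\|1_{\Omega\le we^\mu}f_\phi\|_{2p(\mu)}\le Cw(r_i)g(\mu)^4(r/r_i)^{\zeta/4}.
\]
Apply that lemma, with $3/(2p)\le\zeta/4$, and sum over $i\le j$:
\begin{equation}\label{cut}
\big\|1_{\Omega\le we^\mu}\max_Q|\om-h_j|\big\|_{2p(\mu)}\le C\zeta^{-1}wg(\mu)^4(r_j/r)^{\zeta/2}.
\end{equation}
The choice $\mu=2\lambda$ gives the first term of the claim.

For $\mu=2\lambda+1,2\lambda+2,\dots$, the event $we^{\mu-1}<\Omega\le we^\mu$ forces $\max|\om-h|\ge we^{\mu-2}$, because $|h|\le we^\lambda$. By (\ref{cut}) its probability is at most $e^{-\mu p(\mu)}$. As $p(\mu)\ge32p(\lambda)$, we get
\[
\|\Omega1_{\Omega>we^{2\lambda}}\|_{2p}\le w\sum_\mu e^{-15\mu}\le we^{-\lambda}/2 .
\]
Since $|\om-h_j|\le2\Omega$, this gives the second term. The last assertion is Markov's inequality.
\end{proof}

This lemma allows us to transfer estimates from a small box to a larger system.

\begin{lemma}\label{transfer}
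Let $S\subset Q'\subset Q$, with $Q'$ of size $r'\le r$, and let $\nu\in\{6,8\}$. Suppose that for all $\mu$, every system of type $(r',\mu)$ on $Q'$ satisfies $\|\Delta_S\|_{p(\mu)}\le Cs(r')g(\mu)^\nu$. Then every system of type $(r,\lambda)$ on $Q$ satisfies
\[
\|\Delta_S\|_p\le Cr'w^2g^\nu(r'/r)^\zeta .
\]
By $\mathrm H(A)$, this applies to $S=Q'$ with $\nu=8$.
\end{lemma}

\begin{proof}
For $\mu\ge\lambda$, restrict to $|\om|\le2we^\mu$ on $\partial Q'$. The result has type $(r',\mu')$, where $\mu'=\mu+1+\zeta\ln(r/r')$. By Lemma \ref{tube}, (R1) and Markov's inequality, $|\Delta_S|\le T+Cs(r')g(\mu')^\nu$ except with probability $5e^{-p(\mu)}$. Use (\ref{slow}) and convert tails into moments.
\end{proof}

\subsection{Narrow boundary conditions}

The rough bounds lose powers of $N$. We now recover them when the boundary values lie in a ball of moderate radius. This is where the uncertainty principle is used.

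\begin{lemma}\label{narrow}
Let $w/N\le\rho\le N^{20}w$ and $q_*=N^{1+11\eta}$. Every $\rho$-bounded system on a box $Q$ of size $r\le L$ satisfies
\[
\big\|\max_Q|\om-h|\big\|_{q_*}\le CN^{-2\eta}\rho,\qquad\|\Delta_Q\|_{q_*}\le r\rho^2 .
\]
\end{lemma}

\begin{proof}
The system has type $(r,\lambda_0^3)$, for which $p=N^{1+15\eta}$ and $g\le N^4$. Put
\[
\delta=N^{-1/3+10\eta},\qquad M=\exp(N^{1/3-14\eta}),\qquad v_*=N^{2\eta}\delta\rho .
\]
Then $w/N^2\le v_*\le\rho$ and $\delta\ln M=N^{-4\eta}$. Since $\zeta\ge N^{-\alpha}$, we have $M^{-\zeta}\le e^{-N^\eta}$, which is smaller than any power of $N$.

Let $\mathrm S(v,q)$ be the statement that $\|\Delta_{Q'}\|_q\le r'v^2$ for all $1\le r'\le r$ and all boxes $Q'\subset Q$ of size $r'$. Lemma \ref{transfer} gives $\mathrm S(N^{20}w,p)$. We show that, for $v_*\le v\le N^{20}w$ and $N\le q\le p$, $\mathrm S(v,q)$ implies both
\begin{equation}\label{boot}
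\big\|\max_Q|\om-h|\big\|_q\le Cv\ln M\qquad\text{and}\qquad\mathrm S(N^{-\eta/2}v,\ q/\ln^2N).
\end{equation}
At most $45/\eta$ iterations then give $\mathrm S(v_*,q_*)$. Together with the first part of (\ref{boot}), this proves the lemma.

\emph{The width.} There are at most $C\ln M$ indices $j$ with $r_j>r/M$. By Lemma \ref{modes} and (\ref{force}), each contributes at most $CM^{3/2q}v\le Cv$. Here we used $qT\le v^2$, which holds for $A_0$ large. By Lemma \ref{tube}, the smaller scales contribute together at most $w(N^{20}M^{-\zeta/2}+e^{-\lambda_0})\le v$. This proves the first part of (\ref{boot}). It follows that $\|\Omega\|_q\le W\equiv\rho+Cv\ln M$, where
\begin{equation}\label{W}
v\le W\le Nv,\qquad\delta W\le CN^{-2\eta}v .
\end{equation}

\emph{The blocks.} Let $Q'$ have size $r'$, and put $b=r'q^{-1/3}$. If $b<1$, the required bound follows from (\ref{gauss}) for $A_0$ large. Otherwise take the \emph{Whitney decomposition} of $Q'$. It consists of the maximal dyadic cubes $B$ with $3B\subset Q'$, and of the remaining sites, counted as cubes of side $1$. Its cubes of side $\ell$ lie within $C\ell$ of the boundary, so there are at most $C(r'/\ell)^2$ of them.

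Cut the cubes of side larger than $b$ into dyadic cubes of side in $(b/2,b]$. Let $B_0$ be the union of the cubes of side at most $r'/M$. Call the others $B_1,\dots,B_m$, with sides $\ell_i$. Then
\[
m\le M^3,\qquad r'/M<\ell_i\le b,\qquad\sum\ell_i^2\le Cr'^2(q^{1/3}+\ln M)\le Cr'^2q^{1/3}.
\]
Let $\phi_i$ be $1$ on $B_i$ and decrease linearly to zero within $3B_i$. For a single site take its indicator. Then $\kappa\le C\ell_i$, and (\ref{force}) gives $\|f_{\phi_i}\|_q\le C\ell_iv$. We apply Lemma \ref{conc} with
\[
d=4W,\qquad\sigma_i=C\ell_ivW/N\quad(i\ge1),\qquad\sigma_0=bvW/N .
\]
The hypothesis on the forces is satisfied. It remains to bound the $X_i$.

\emph{The distant noise.} Let $i\ge1$. Restrict to $\Omega\le3W$, which fails with probability at most $e^{-q}$. The restricted free energy is a Lipschitz function of the noise on $B_i\times\{|y|>4W\}$, with constant $\ell_i^{3/2}\epsilon(W)$. By Gaussian concentration and (R1), except with probability $5e^{-q}$,
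\[
|X_i|\le T+C\sqrt q\,\ell_i^{3/2}\epsilon(W).
\]
We have $1-\gamma\le2-1/(2\zeta)$ and $W\ge Ar^\zeta/N^2$. So (\ref{tail}) gives
\[
\ell_i^{1/2}\epsilon(W)\le\sqrt{C_0}\,W^2(r^\zeta/W)^{1/2\zeta}\le\sqrt{C_0}\,W^2N^2/A .
\]
By (\ref{W}), the bound on $|X_i|$ is less than $\sigma_i$ for $A_0$ large.

\emph{The boundary layer.} By (\ref{rio}) and Lemma \ref{transfer}, summing over dyadic $\ell$,
\[
\|X_0\|_q^2\le Cq\sum_{\ell\le r'/M}(r'/\ell)^2\,\ell^2w^4N^{64}(\ell/r)^{2\zeta}\le r'^2w^4N^{70}M^{-2\zeta}\le(\sigma_0/e)^2 .
\]
Thus $\PP(|X_0|>\sigma_0)\le e^{-q}$.

\emph{The gain.} The number $a$ of Lemma \ref{conc} satisfies
\[
a\le Cq^{2/3}r'vW/N\le C\delta r'vW\le CN^{-2\eta}r'v^2 .
\]
Its two side conditions hold, since $m\le M^3$ and $a\le CqM\min\sigma_i$. Put $q'=q/\ln^2N$. That lemma, H\"older's inequality and $\mathrm S(v,q)$ give
\[
\|\Delta_{Q'}\|_{q'}\le2a+r'v^2e^{-(\ln^2N-1)/100}\le N^{-\eta}r'v^2 .
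\]
This is the second part of (\ref{boot}).
\end{proof}

\subsection{General boundary conditions}

Away from the boundary, a general system can be reduced to narrower ones by fixing its harmonic part. Lemma \ref{net} keeps the cost of this reduction small.

\begin{lemma}\label{interior}
Let $B$ be a dyadic cube, and let $Q=3B$ have side $r\le L$. Every system of type $(r,\lambda)$ on $Q$ satisfies $\|\Delta_B\|_p\le Csg^6$.
\end{lemma}

\begin{proof}
It is enough to prove, for every $\lambda$, that
\begin{equation}\label{goal}
\PP(|\Delta_B|>Csg^6)\le Ce^{-p}.
\end{equation}

\emph{Case $\lambda\le\lambda_1\equiv\lambda_0^2$.} The system has type $(r,\lambda_1)$. Put $p_1=p(\lambda_1)=N^{1+10\eta}$, $i_*=\lceil15/\eta\rceil$ and $W_i=N^{15-i\eta}w$. Choose concentric cubes $Q=Q_0\supset\dots\supset Q_{i_*+1}=B$ with gaps at least $cr$. If $r$ is too small for this, (\ref{gauss}) suffices. Let $h^i$ be the harmonic extension of $\om$ from $\partial Q_i$, and put
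\[
\cG_i=\Big\{\max_{Q_i}|\om-h^i|\le W_i,\quad\Omega\le2we^{\lambda_1}\Big\}.
\]
Since $g(\lambda_1)^6\le N^{15}$, Lemma \ref{tube} shows that $\cG_0$ fails with probability at most $e^{-2p_1}$.

Let $i\le i_*$. By Lemma \ref{net} there is a list of at most $\exp(CN\lambda_1^4)\le e^{p_1}$ harmonic functions such that, on $\cG_i$, $\om$ is within $2W_i$ of one of them on $\partial Q_{i+1}$. Sort the configurations by the first function of the list with this property. By (R2), each class is a $2W_i$-bounded system on $Q_{i+1}$, to which Lemma \ref{narrow} applies.

Subtracting a harmonic function does not change $\om-h^{i+1}$. So in each class $\max_{Q_{i+1}}|\om-h^{i+1}|$ exceeds $W_{i+1}$ with probability at most $(CN^{-\eta})^{q_*}\le e^{-2p_1}$. By (R1), $\PP(\cG_i\setminus\cG_{i+1})\le e^{-p_1}$. Hence $\cG_{i_*}$ fails with probability at most $Ce^{-p_1}$.

At the last step $W_{i_*}\le w$, so each class satisfies $\|\Delta_B\|_{q_*}\le4s$. Markov's inequality, a union bound over the classes, (R3) and (R1) give $\PP(|\Delta_B|>Cs)\le Ce^{-p_1}$. This is stronger than (\ref{goal}).

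\emph{Case $\lambda>\lambda_1$.} These deviations are so rare that summing over smaller cubes is enough. Let $m$ be the power of $2$ in $[g^3,2g^3)$. If $B$ has side less than $m$, (\ref{gauss}) suffices. Otherwise cut $B$ into $m^3$ cubes of side $\ell=r/(3m)$, and group them into eight families by the parity of their position. Resampling the families in turn, we see that it is enough to prove (\ref{goal}) for the union $S$ of one family. Let $\Gamma$ be the union of the boundaries of its cubes. It is disjoint from $S$.

By Lemmas \ref{tube} and \ref{net}, there is a list of at most $e^p$ harmonic functions such that, except with probability $e^{-2p}$, $\om$ is within $2wg^6$ of one of them on $\Gamma$. Sort the configurations as before. We have $2wg^6\le w(\ell)e^{\sqrt\lambda}$ and $\sqrt\lambda\ge\lambda_0$. So by (R2) each class induces, on each small cube, a system of type $(\ell,\sqrt\lambda)$.

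We use $\mathrm H(A)$ twice, with $s(\ell)\le s/m$. At level $\sqrt\lambda$ it bounds the conditional standard deviation for one cube by $sg^4/m$. At level $\lambda$ it bounds the $L^p$ norm by $sg^8/m$. Inequality (\ref{ros}) now gives, in each class,
\[
\|\Delta_S\|_p\le Cs\big(\sqrt{pm}\,g^4+p\,m^{3/p-1}g^8\big)\le Csg^6 .
\]
By Markov's inequality, $e^2$ times this bound is exceeded with probability at most $e^{-2p}$. A union bound, (R3) and (R1) give (\ref{goal}).
\end{proof}

\subsection{Closing the induction}

Take a system of type $(r,\lambda)$, and the Whitney decomposition of its box $Q$. For a cube $B$ of side $\ell$ with $3B\subset Q$, Lemmas \ref{interior} and \ref{transfer} give
\[
\|\Delta_B\|_p\le C\ell w^2g^6(\ell/r)^\zeta .
\]
The remaining single sites obey the same bound, by (\ref{gauss}). There are at most $C(r/\ell)^2$ cubes of side $\ell$, so (\ref{rio}) yields
\[
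\|\Delta_Q\|_p\le C\sqrt p\;rw^2g^6\Big(\sum_{\ell\le r\ \rm dyadic}(\ell/r)^{2\zeta}\Big)^{1/2}\le C\sqrt{p/\zeta}\;sg^6\le\tfrac14sg^8 .
\]
Halving $A$ divides $s$ by $4$ and only shrinks the class of systems. This proves (\ref{halve}).

Starting from $A=2^iA_0$ with $i$ large, we reach $\mathrm H(A_0)$. The manifold of Section II is $0$-bounded, so it has type $(L,\lambda)$ for every $\lambda$. Now $\mathrm H(A_0)$ bounds every moment of $F-\E F$, and Lemma \ref{tube} bounds every moment of $\max|\om|$. This proves Theorem \ref{upper}.

\section{Long range correlations}

For Theorem \ref{exact} we only need the lower bounds. As in \cite{AW}, we obtain them by projecting on a linear function of the noise. In this section the constants may depend on $N$, $k$ and $T_0$.

Put $b=N/2+\gamma-1<N$. Fix a unit vector $\hat e$ and a nonzero smooth function $\chi\ge0$ supported in the unit ball. For $R\ge1$ set
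\[
\chi_R(y)=\chi(y/R)-\chi(y/R-K\hat e).
\]
By (\ref{power}), $|k*\chi_R|\le CR^{N-b}$ everywhere. If the constant $K$ is large, also $k*\chi_R\ge cR^{N-b}$ on the ball of radius $R$. Take for $R$ a large multiple of $L^\zeta$. By Theorem \ref{upper} the manifold lies in this ball with probability close to one, so
\[
\E\,(k*\chi_R)(\om_x)\ge cR^{N-b}\qquad(x\in\Lambda).
\]

We can write $\chi_R=\hat e\cdot\nabla\psi$, with $\psi$ compactly supported and $\int\psi^2\le CR^{N+2}$. Let $\phi_x=\prod_{i=1}^3\sin(\pi x_i/(L+1))$ on $\Lambda$, and define
\[
X=\sum_x\phi_x\,\xi_x(\psi),\qquad X'=\hat e\cdot\partial X=\sum_x\phi_x^2\,\xi_x(\chi_R).
\]
The mean of $FX$ is invariant under $\theta_u$. Differentiating in $u$, and then integrating by parts in the Gaussian noise,
\[
-\E\big[\langle\hat e\cdot f_\phi\rangle X\big]=\E[FX']=\sum_x\phi_x^2\,\E(k*\chi_R)(\om_x)\ge cL^3R^{N-b}.
\]
Both $X$ and $X'$ are centred, with $\E X^2\le CL^3R^{N+2}$ and $\E X'^2\le CL^3R^N$. The Cauchy--Schwarz inequality gives
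\[
\E|f_\phi|^2\ge cL^3R^{-2\gamma},\qquad\operatorname{Var}F\ge cL^3R^{2-2\gamma}.
\]
Since $\phi$ is the lowest Dirichlet eigenfunction, summation by parts gives $|f_\phi|^2\le CL^{-1}\sum_x|\om_x|^2$. With $R\asymp L^\zeta$ and $2\gamma\zeta=1-2\zeta$, these are the lower bounds of Theorem \ref{exact}.

\section{Physical interpretation of the bounds}

The factor $1/N$ of Lemma \ref{unc} has a geometrical meaning. Two balls of radius $W$ in $N$ dimensions share little of their volume once their centres are much farther apart than $W/\sqrt N$. A manifold of width $W$ thus sees a new disorder after a displacement much smaller than its width. The force along a typical direction is smaller than the total force by another factor $\sqrt N$. The free energy cannot vary by much more than the product of this distance and this force. No description of the metastable states is needed for this argument.

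Let us summarize what has been obtained, and what has not.

a) For $D=3$ and each $\gamma>1$, the replica exponent is exact as soon as $N$ exceeds a fixed power of $\gamma$, up to a constant. Any power larger than $3$ will do. The limit $L\to\infty$ is taken at fixed $N$, and there are no logarithmic corrections.

b) For ground states in the finite range potentials of \cite{DEHP}, the width lies between $cL^{1/(4+N)}$ and $CL^{N^{-\alpha}}$. In particular the correction to the $N=\infty$ exponent is neither exponentially nor merely logarithmically small.

c) We have not reached the order $1/N$ expected from \cite{BF}, and we have not shown that the short range exponent exists as a limit. Two steps of the proof are wasteful. We add the displacements of the different scales as if they were parallel, and we add the fluctuations of the $N$ blocks as if they had the same sign.

d) The gain uses the fact that the stiffness $\ell^{D-2}$ of a block grows with its side. It disappears for $D\le2$, about which we make no claim.

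\end{document}
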